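\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\W}{\mathscr P}
\newcommand{\Q}{\mathscr Q}
\newcommand{\G}{\mathcal G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Beta-expansions and a Weyl law]{A Weyl law and determinantal statistics for the transfer operators of beta-expansions}
\author{Claude}
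\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines the distribution of the discrete spectrum, on $BV([0,1])$, of the transfer operator $\W$ of the map $x\mapsto\beta x-\lfloor\beta x\rfloor$ for a typical base $\beta>1$. For the Parry numbers studied in \cite{CHS}, only finitely many eigenvalues $\zeta_j$ lie outside the disk $|z|\le\beta^{-1}$. We prove that for almost every $\beta$ they obey the Weyl law
\[
\#\{j:\ |\zeta_j|>\beta^{-1}e^{\eps}\}=\frac1{2\eps}+O(\eps^{-1+\kappa}),\qquad\eps\searrow0,
\]
with $\kappa>0$, and that their arguments are equidistributed. Their local correlation functions converge to those of the Bergman determinantal process, which describes truncated random unitary matrices.

Furthermore, the order $1/\eps$ is correct in every sector for all $\beta$ outside a set of Hausdorff dimension zero. Outside such a set, every piecewise affine interval map with slopes $\pm\beta$ has infinitely many discrete eigenvalues. As an application, for almost every $\beta$ and every $C^2$ probability density $F$, an expansion of $\W^rF$ with error rate $\beta^{-r}e^{\eps r}$ needs $(1+o(1))/(2\eps)$ terms.
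\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The setting}

For $\beta>1$ and $x\in[0,1]$ put $T_\beta(x)=\beta x-\lfloor\beta x\rfloor$. The greedy digits $d_k(x)=\lfloor\beta T_\beta^k(x)\rfloor$, $k\ge0$, satisfy $x=\sum_kd_k(x)\beta^{-k-1}$. We write
\[
b_k=T_\beta^k(1),\qquad a_k=d_k(1),\qquad\Delta_\beta(z)=1-\sum_{k\ge0}a_kz^{k+1}\quad(|z|<1).
\]
One calls $\beta$ a Parry number if $(a_k)$ is eventually periodic. One of our results applies to a much larger class of maps.

\begin{definition}
A map $T:[0,1]\to[0,1]$ has \emph{constant slope} $\beta>1$ if there are points $0=x_0<\dots<x_m=1$ such that $T$ is affine with slope $\beta$ or $-\beta$ on each $(x_{i-1},x_i)$.
\end{definition}

The transfer operator of such a map is $(\W f)(x)=\beta^{-1}\sum_{T(y)=x}f(y)$. It preserves integrals. We let it act on the space $BV$ of functions of bounded variation on $[0,1]$, identified when they agree almost everywhere.

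For $d\ge1$ let $\G_d$ be the set of power series $f(z)=1+\sum_{k\ge1}c_kz^k$ with $c_k\in\Z$ and $|c_k|\le(k+1)^d$. The next lemma is a form of the classical link between eigenvalues, zeta functions and kneading determinants \cite{HK,BK,MT,FLP}. A short proof is included in Appendix \ref{appA}.

\begin{lemma}\label{det}
Let $T$ have constant slope $\beta$. There exist $d$ and $\Delta\in\G_d$, with $\Delta(1/\beta)=0$, such that the spectrum of $\beta\W$ in $|\lambda|>1$ consists of the solutions of $\Delta(1/\lambda)=0$. Each of them is an eigenvalue whose algebraic multiplicity is the order of the zero. For $T=T_\beta$ one can take $\Delta=\Delta_\beta$.
\end{lemma}

The eigenvalues of $\W$ with modulus greater than $\beta^{-1}$ will be called \emph{discrete}. We list them with algebraic multiplicity as
\[
\zeta_j=\lambda_j/\beta,\qquad\lambda_j=e^{t_j+i\theta_j},\qquad t_1\ge t_2\ge\dots>0,\qquad\theta_j\in\T=\R/2\pi\Z.
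\]
For $\eps>0$ and an arc $I\subset\T$ we set
\[
N(\eps,I)=\#\{j:\ t_j>\eps,\ \theta_j\in I\},\qquad N(\eps)=N(\eps,\T).
\]

\subsection{Earlier results on the number of discrete eigenvalues}

Cornean, Herbst and S{\o}rensen \cite{CHS} treat the bases for which $\Delta_\beta$ is a polynomial. They expand $\W^rF$ in terms of the finitely many $\zeta_j$. When the Parry polynomial is Parry--Pisot and $F$ is smooth, they also identify the term of order $\beta^{-r}$. The discrete spectrum is finite for every Parry number, since $\Delta_\beta$ is then rational. However, there are only countably many such bases.

For general bases, Flatto, Lagarias and Poonen \cite{FLP} showed that the set of $\beta$ for which $1$ is the only discrete eigenvalue is closed and totally disconnected. They also constructed a dense set of $\beta$ with infinitely many negative discrete eigenvalues. Suzuki \cite{Su} deduced that having at least $k$ discrete eigenvalues is an open and dense property for each $k$, and studied how they depend on $\beta$. We know of no earlier result on the growth of $N(\eps)$ for a typical base.

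\subsection{Two objects which describe the limits}

Let $\nu$ be the $T_\beta$-invariant probability measure whose density $h$ is proportional to $\sum_k\beta^{-k}\chi_{[0,b_k]}$, see \cite{Re,Pa}. The first object is the spectral density of the digits under $\nu$:
\[
S_\beta(\theta)=\sum_{k\in\Z}\Gamma(k)e^{ik\theta},\qquad\Gamma(k)=\int(d_0-\bar d)(d_{|k|}-\bar d)\,d\nu,\qquad\bar d=\int d_0\,d\nu .
\]

\begin{lemma}\label{spec}
The function $S_\beta$ is continuous and strictly positive. The map $\beta\mapsto S_\beta\in C(\T)$ is H\"older continuous on every compact subinterval of $(1,\infty)$.
\end{lemma}

We prove this in Appendix \ref{appB}. Throughout, $\av{g}=\frac1{2\pi}\int_\T g(\theta)\,d\theta$, and convolutions on $\T$ carry the same normalization. We put $\sigma_\beta=\exp(\frac12\av{\log S_\beta})$.

The second object lives on $\HH=\{\operatorname{Re}w>0\}$. With independent standard complex Gaussian variables $g_k$, let
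\[
Z(w)=\frac{\sqrt2}{w+1}\sum_{k\ge0}g_k\Big(\frac{w-1}{w+1}\Big)^k .
\]
Then $\E Z(w)\overline{Z(w')}=1/(w+\overline{w'})$ and $\E Z(w)Z(w')=0$. Peres and Vir\'ag \cite[Theorem 1]{PV} proved that the zeros of $\sum g_kz^k$ form the determinantal process on the unit disk with kernel $\pi^{-1}(1-z\overline{z'})^{-2}$. After a change of variables, the zeros of $Z$ have the correlation functions
\[
\varrho_m(w_1,\dots,w_m)=\det\Big[\frac1{\pi(w_a+\overline{w_b})^2}\Big]_{a,b=1}^m
\]
with respect to area. We call this point process the \emph{Bergman process}.

\section{The Main Results}

\subsection{The Weyl law for almost every base}

Let $\gamma_E$ be Euler's constant.

\begin{theorem}\label{weyl}
Let $T=T_\beta$ and $\kappa=1/202$. For Lebesgue almost every $\beta>1$ the following hold, with implied constants depending on $\beta$:
\begin{enumerate}
\item $N(\eps)=\dfrac1{2\eps}+O(\eps^{-1+\kappa})$ as $\eps\searrow0$;
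\item $\eps N(\eps,I)\to|I|/(4\pi)$ for every arc $I$;
\item $|\lambda_1\lambda_2\cdots\lambda_k|=e^{(1-\gamma_E)/2}\,\sigma_\beta\sqrt k\,\big(1+O(k^{-\kappa})\big)$.
\end{enumerate}
\end{theorem}

Section \ref{pfweyl} contains the proof. We have not tried to optimize $\kappa$.

\subsection{The local statistics of the eigenvalues}

We now magnify the spectrum by the factor $1/\eps$ around the point $\beta^{-1}e^{i\theta}$. Let $\Xi_{\eps,\theta}$ be the configuration of all $w\in\HH$, counted with multiplicity, such that $\beta^{-1}e^{i\theta+\eps w}$ is an eigenvalue of $\W$.

\begin{theorem}\label{local}
Let $T=T_\beta$. For almost every $\beta>1$ the following holds. If $\theta$ is uniformly distributed on $\T$, then $\Xi_{\eps,\theta}$ converges in law to the Bergman process as $\eps\searrow0$, in the vague topology. Moreover, for all $m\ge1$ and $\phi\in C_c(\HH^m)$,
\[
\lim_{\eps\searrow0}\frac1{2\pi}\int_\T\ \sideset{}{^{\neq}}\sum_{w_1,\dots,w_m\in\Xi_{\eps,\theta}}\phi(w_1,\dots,w_m)\,d\theta=\int_{\HH^m}\phi\,\varrho_m ,
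\]
where the sum is over ordered $m$-tuples of different members of the configuration.
\end{theorem}

See Section \ref{pflocal} for the proof.

\begin{remark}
In Theorem \ref{local} the operator is fixed, and the only average is over the position in its spectrum. The Bergman process is also the limit of the eigenvalues of a large Haar unitary matrix with one row and one column removed \cite{ZS}. Thus almost every individual beta-map has random matrix statistics.
\end{remark}

\begin{remark}
For power series with independent coefficients, convergence to the Bergman process near a fixed boundary point is due to Ledoan, Merkli and Starr \cite{LMS}. There the average is over the coefficients. Freezing the coefficients and randomizing the angle is an idea of Salem and Zygmund \cite{SZ}, which Angst and Poly \cite{AP} applied to zeros of trigonometric polynomials. For the role of logarithmic integrability in counting zeros see \cite{NNS}. Our coefficients $a_k$ are dependent and are all functions of the single parameter $\beta$. Schmeling \cite{Sc} showed that they have the frequencies prescribed by $\nu$ for almost every $\beta$, but we need finer information.
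\end{remark}

\subsection{The exceptional bases have dimension zero}

If we only ask for the order of magnitude, the exceptional set becomes much smaller.

\begin{theorem}\label{dimzero}
There is a set $E\subset(1,\infty)$ of Hausdorff dimension zero such that for $\beta\notin E$ and $T=T_\beta$:
\begin{enumerate}
\item there are infinitely many discrete eigenvalues, and for some $C=C(\beta)$,
\[
C^{-1}\sqrt k\le|\lambda_1\lambda_2\cdots\lambda_k|\le C\sqrt k,\qquad k\ge1;
\]
\item for every arc $I$ of positive length,
\[
0<\liminf_{\eps\searrow0}\eps N(\eps,I)\le\limsup_{\eps\searrow0}\eps N(\eps,I)<\infty .
\]
\end{enumerate}
In particular, the discrete eigenvalues accumulate at every point of the circle $|z|=\beta^{-1}$.
\end{theorem}

We prove this in Section \ref{pfdim}, independently of the previous two theorems. It shows that the closed set considered in \cite{FLP} has dimension zero. The set $E$ is necessarily residual, hence uncountable (Remark \ref{residual}).

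\subsection{General maps of constant slope}

One exceptional set of slopes serves for all maps at once, whatever the number, position and orientation of the branches.

\begin{theorem}\label{general}
There is a set $E'\subset(1,\infty)$ of Hausdorff dimension zero with the following property. The transfer operator of every map of constant slope $\beta\notin E'$ has infinitely many discrete eigenvalues, and
\[
\liminf_{k\to\infty}\frac{\log|\lambda_1\lambda_2\cdots\lambda_k|}{\log k}\ge\frac12 .
\]
\end{theorem}

The proof occupies Section \ref{pfgen}. The theorem covers tent maps, negative bases, and the maps $\beta x+\alpha\bmod1$ for every $\alpha$. The constant $1/2$ is optimal by Theorem \ref{dimzero}.

\subsection{The length of asymptotic expansions of $\W^rF$}

Let $T=T_\beta$, $F\in BV$ and $\eps>0$. Let $\mathfrak m_F(\eps)$ be the least value of $m_1+\dots+m_s$ for which there are $\eta_i\in\C\setminus\{0\}$ and $v_{i,l}\in L^1([0,1])$ with
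\begin{equation}\label{expansion}
\limsup_{r\to\infty}\Big\|\W^rF-\sum_{i=1}^s\sum_{l=0}^{m_i-1}r^l\eta_i^r\,v_{i,l}\Big\|_{L^1}^{1/r}\le\beta^{-1}e^\eps .
\end{equation}

\begin{corollary}\label{length}
Let $F\in C^2([0,1])$ with $\int_0^1F\,dx\ne0$. For every $\beta>1$ we have $\mathfrak m_F(\eps)=N(\eps)+O(1)$ as $\eps\searrow0$. Hence $\mathfrak m_F(\eps)\sim1/(2\eps)$ for the bases of Theorem \ref{weyl}. For $\beta\notin E$, no finite expansion of this form has error $O(\beta^{-r})$, even in $L^1$.
\end{corollary}

This is derived in Section \ref{pflength}.

\begin{remark}
We do not know whether every non-Parry base, for instance $\beta=3/2$, has infinitely many discrete eigenvalues.
\end{remark}

\section{Proofs of the Main Results}

For $f\in\G_d$ we write its zeros in the unit disk as $e^{-t_j-i\theta_j}$, with $t_1\ge t_2\ge\cdots$, and we define $N(\eps)$ as before. For $f=\Delta$ this agrees with the earlier notation. Put
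\[
f_\eps(\theta)=f(e^{-\eps-i\theta}),\qquad J_\psi(\eps)=\sum_j\psi(\theta_j)(t_j-\eps)_+,\qquad J=J_1 .
\]
Jensen's formula reads
\begin{equation}\label{jensen}
\av{\log|f_\eps|}=J(\eps)=\int_\eps^\infty N(t)\,dt\ge0 .
\end{equation}
If there are at least $k$ zeros, the definition of $J$ gives
\begin{equation}\label{legendre}
t_1+\dots+t_k=J(t_k)+kt_k=\min_{\eps>0}\big(J(\eps)+k\eps\big).
\end{equation}
The following complements to \eqref{jensen} are proved in Appendix \ref{appA}.

\begin{lemma}\label{green}
Let $f\in\G_d$ and $\eps\searrow0$.
\begin{enumerate}
\item For $\psi\in C^2(\T)$ there is a constant $c_\psi$ with $J_\psi(\eps)=\av{\psi\log|f_\eps|}+c_\psi+O(\eps)$.
\item For every $m\ge1$, the $L^m(\T)$ norm of $\log|f_\eps|$ is $O(\eps^{-2})$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{weyl}}\label{pfweyl}

Set
\[
X_{\eps,\theta}(w)=\sqrt\eps\,\Delta_\beta(e^{-\eps w-i\theta}),\qquad\eps_k=k^{-50},\qquad n=n(\eps)=\lceil\log^2(1/\eps)\rceil .
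\]
We write $O(\eps^\infty)$ for a quantity which is $O(\eps^a)$ for every $a$. A \emph{test function} is a continuous $\Phi:\T\times\C^s\to\R$ which is $C^3$ in the second variable, with all real derivatives of order $0,1,2,3$ in that variable bounded by $1$. Functions are applied to $\mathbf w\in\HH^s$ coordinatewise. The two probabilistic inputs, proved in Appendix \ref{appC}, are as follows.

\begin{lemma}\label{clt}
Fix $\mathbf w\in\HH^s$ and a sequence of test functions $\Phi_k$. For almost every $\beta$ and all sufficiently large $k$,
\[
\Big|\av{\Phi_k\big(\theta,X_{\eps_k,\theta}(\mathbf w)\big)}-\av{\E\,\Phi_k\big(\theta,S_\beta(\theta)^{1/2}Z(\mathbf w)\big)}\Big|\le\eps_k^{1/40}.
\]
\end{lemma}

\begin{lemma}\label{small}
For almost every $\beta$, the set $\{\theta:|\Delta_\beta(e^{-\eps-i\theta})|\le e^{-n^4}\}$ has measure $O(\eps^\infty)$ along the sequence $\eps=\eps_k$.
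\end{lemma}

Write $X=X_{\eps,\theta}(1)$ and $G=S_\beta(\theta)^{1/2}Z(1)$. By Lemma \ref{spec}, $G$ is a complex Gaussian variable whose variance $S_\beta(\theta)/2$ is bounded above and below. Let $\psi$ range over the nonnegative trigonometric polynomials with rational coefficients. We claim that for almost every $\beta$, all such $\psi$ and all integers $m\ge1$,
\begin{equation}\label{logmom}
\av{\psi\,(\log|X|)^m}=\av{\psi\,\E(\log|G|)^m}+O(\eps^{2\kappa}),\qquad\eps=\eps_k .
\end{equation}

Let $\tau=\eps^{1/200}$. Choose a smooth $\omega:\C\to[0,1]$ which equals $1$ for $2\tau\le|y|\le1/\tau$, vanishes outside $\tau<|y|<2/\tau$, and has derivatives of order $j$ of size $O(\tau^{-j})$. For $m\ge0$, the function $\psi(\theta)\omega(y)(\log|y|)^m$ is $O(\tau^{-3}n^m)$ times a test function. Since $\eps^{1/40}=\tau^5$, countably many applications of Lemma \ref{clt} give
\begin{equation}\label{cut}
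\av{\psi\,\omega(X)(\log|X|)^m}=\av{\psi\,\E\,\omega(G)(\log|G|)^m}+O(\tau^2n^m).
\end{equation}
On the Gaussian side, $\E(1-\omega(G))|\log|G||^m=O(\tau^2n^m)$. In particular, the case $m=0$, $\psi=1$ of \eqref{cut} shows that $\av{1-\omega(X)}=O(\tau^2)$.

Outside the set of Lemma \ref{small} we have $\sqrt\eps\,e^{-n^4}\le|X|\le C\eps^{-1/2}$, so $|\log|X||\le2n^4$. The integral of $|\log|X||^m$ over that set is $O(\eps^\infty)$, by Cauchy--Schwarz and Lemma \ref{green}(ii). Therefore
\[
\av{(1-\omega(X))\,|\log|X||^m}=O(\tau^2n^{4m}).
\]
As $\tau^2=\eps^{1/100}$ and $2\kappa=1/101$, the claim follows.

Now $\E\log|G|=\frac12\log(S_\beta(\theta)/2)-\frac12\gamma_E$. Thus \eqref{logmom} with $m=1$ and Lemma \ref{green}(i) yield
\begin{equation}\label{Jasy}
J_\psi(\eps)=\frac{\av\psi}2\log\frac1{2\eps}+C_\psi+O(\eps^{2\kappa})
\end{equation}
along $\eps_k$. By \eqref{jensen}, the constant for $\psi=1$ is $C_1=\log\sigma_\beta-\gamma_E/2$. Since $J_\psi$ is monotone and $\log(\eps_k/\eps_{k+1})=O(\eps_k^{1/50})$, formula \eqref{Jasy} holds for all small $\eps$.

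The function $N_\psi(t)=\sum_{t_j>t}\psi(\theta_j)$ is nonincreasing and $J_\psi(\eps)=\int_\eps^\infty N_\psi$. Hence for $0<s<1$,
\[
\frac{J_\psi(\eps)-J_\psi((1+s)\eps)}{s\eps}\le N_\psi(\eps)\le\frac{J_\psi((1-s)\eps)-J_\psi(\eps)}{s\eps}.
\]
Taking $s=\eps^\kappa$ we get $\eps N_\psi(\eps)=\av\psi/2+O(\eps^\kappa)$. With $\psi=1$ this is (i). By uniform approximation, $\eps\sum_{t_j>\eps}\delta_{\theta_j}$ converges weakly to $d\theta/(4\pi)$, which is (ii). Finally, (i) gives $2kt_k=1+O(k^{-\kappa})$. Inserting this and \eqref{Jasy} into \eqref{legendre} proves (iii). \qed

\subsection{Proof of Theorem \ref{local}}\label{pflocal}

By Lemma \ref{det}, $\Xi_{\eps,\theta}$ is the zero set of $X_{\eps,\theta}$. We regard $X_{\eps,\theta}$, with $\theta$ uniform, as a random element of the space of holomorphic functions on $\HH$ with locally uniform convergence.

For $\eps\le1$, Parseval's identity gives $\av{|X_{\eps,\theta}(w)|^2}\le C(1+1/\operatorname{Re}w)$. The mean value inequality then shows that
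\begin{equation}\label{tight}
\sup_{\eps\le1}\av{\max_{Q}|X_{\eps,\theta}|^2}<\infty\qquad\text{for every compact }Q\subset\HH .
\end{equation}
By Montel's theorem the laws are tight.

Apply Lemma \ref{clt} to all $\mathbf w$ with rational coordinates and to countably many fixed test functions, independent of $\theta$, which span a dense subspace of $C_0(\C^s)$. For almost every $\beta$ this identifies every limit law along $\eps_k$. Thus $X_{\eps_k,\theta}$ converges in law to $S_\beta(\theta)^{1/2}Z$, with $\theta$ and $Z$ independent. For $\eps_{k+1}\le\eps\le\eps_k$ we have
\begin{equation}\label{dilate}
X_{\eps,\theta}(w)=(\eps/\eps_k)^{1/2}X_{\eps_k,\theta}(w\eps/\eps_k),\qquad\eps/\eps_k\to1,
\end{equation}
so the convergence holds as $\eps\searrow0$. The limit is almost surely not identically zero and has the same zeros as $Z$. By Hurwitz's theorem, $\Xi_{\eps,\theta}$ converges in law to the Bergman process.

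For the correlation functions it is now enough to bound, uniformly in small $\eps$, all moments of the number of zeros in a compact set $Q$. By \eqref{dilate} we may take $\eps=\eps_k$, after enlarging $Q$. Jensen's formula in the variable $(w-1)/(w+1)$ bounds this number by
\[
C\Big(\log^+\max_{Q'}|X_{\eps,\theta}|+\big|\log|X_{\eps,\theta}(1)|\big|\Big)
\]
for a larger compact set $Q'$. All moments of the first term are bounded by \eqref{tight}, and those of the second by \eqref{logmom} with even $m$. \qed

\subsection{Proof of Theorem \ref{dimzero}}\label{pfdim}

A series with too few zeros has a small geometric mean on circles. We will show that most of its coefficients can then be predicted from the earlier ones, using a linear predictor taken from a short list. Consequently there are very few such series.

\begin{definition}
A family $\mathcal F\subset\G_d$ is \emph{thin} if for every $\delta>0$ there are sets $\mathcal V_n\subset\Z^n$, with $\#\mathcal V_n\le e^{\delta n}$ for large $n$, such that each $f\in\mathcal F$ has $(c_1,\dots,c_n)\in\mathcal V_n$ for infinitely many $n$.
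\end{definition}

\begin{lemma}\label{cover}
The zeros in the unit disk of all the members of a thin family form a set of Hausdorff dimension zero.
\end{lemma}

This covering argument is in Appendix \ref{appD}. The next lemma rests on rounding a linear prediction. That device goes back to Szeg\H{o}'s theorem on power series with finitely many distinct coefficients, and it is applied to integer-valued processes in \cite{BSW}.

\begin{lemma}\label{predict}
Fix $n\ge1$, $0<\eps\le2/n$, $B,Y>0$ and a bounded measurable $U:\T\to\R$. Consider the series $f\in\G_d$ with $|c_k|\le B$ for $k\le n$ and
\[
\av{e^{2U-2\av U}|f_\eps|^2}\le Y .
\]
They produce at most $\sum_{j\le4e^4Y}\binom nj(2B+1)^j$ different vectors $(c_1,\dots,c_n)$.
\end{lemma}

\begin{proof}
Let $W=\sum W_kz^k$ be the outer function in $|z|<e^{-\eps}$ with $W(0)>0$ and boundary modulus $e^{U(\theta)-\av U}$ at $e^{-\eps-i\theta}$. It is bounded and $W(0)=1$. With $c_0=1$, the coefficients of $Wf$ are
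\[
y_k=c_k+\sum_{l=1}^kW_lc_{k-l}.
\]
Parseval's identity gives $\sum_{k\le n}|y_k|^2\le e^4Y$. So $|y_k|\ge1/2$ for at most $4e^4Y$ indices $k\le n$. At every other index, $c_k$ is the integer nearest to $-\sum_{l=1}^kW_lc_{k-l}$. The vector is therefore determined by the exceptional indices and its entries there.
\end{proof}

We will use the Poisson kernel $P_t(\theta)=\sinh t/(\cosh t-\cos\theta)$. For $0<t\le1$,
\begin{equation}\label{poisson}
P_t(\theta)\ge\frac t{t^2+\theta^2},\qquad|P_t'|\le\frac{P_t}t,\qquad\log|f_{\eps+t}|\le P_t*\log|f_\eps| .
\end{equation}
The last inequality expresses the subharmonicity of $\log|f|$.

\begin{proposition}\label{count}
For all $A\ge1$ and $\delta>0$ there is $D$ with the following property. For all large $n$, the integer series $f=1+\sum c_kz^k$ with
\[
\sup_k|c_k|\le A,\qquad J(1/n)\le\tfrac12\log n-D
\]
produce at most $e^{\delta n}$ different vectors $(c_1,\dots,c_n)$.
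\end{proposition}

\begin{proof}
Let $L$ be a large integer, $D=160L(L+1)$ and $n\ge L$. Split $g=\log(|f_{1/n}|/\sqrt n)$ into its positive and negative parts $g_\pm$. By \eqref{jensen} and Parseval's identity,
\[
\av{g_-}\ge D,\qquad\av{e^{2g_+}}\le1+\av{e^{2g}}\le3A^2 .
\]
Put $V=P_{1/n}*g_-$. From \eqref{poisson} and the convexity of the exponential we get $e^{2V}|f_{2/n}|^2\le n\,P_{1/n}*e^{2g_+}$. Hence
\begin{equation}\label{weighted}
\av{e^{2V}|f_{2/n}|^2}\le3A^2n .
\end{equation}

Divide $\T$ into $q=\lfloor n/L\rfloor$ equal arcs $I_i$, of length at most $4\pi L/n$. If $\theta,\theta'$ lie in the same arc, then $P_{1/n}(\theta-\theta')\ge n/(160L^2)$ by \eqref{poisson}. Therefore
\[
\sum_{i=1}^q\inf_{I_i}V\ge\frac{n\av{g_-}}{160L^2}\ge q(L+1).
\]
We can thus choose integers $0\le U_i\le\inf_{I_i}V$ with $\sum_iU_i=qL$. The step function $U$ with these values satisfies $U\le V$ and $\av U=L$. It belongs to a list, independent of $f$, of length
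\[
\binom{qL+q-1}{q-1}\le\big(e(L+1)\big)^{n/L}.
\]

By \eqref{weighted}, Lemma \ref{predict} applies with $\eps=2/n$ and $Y=3A^2e^{-2L}n$. Put $a=12e^4A^2e^{-2L}$, which is less than $1$ for large $L$. The total number of vectors is at most
\[
\big(e(L+1)\big)^{n/L}\,\big(e(2A+1)/a\big)^{an}.
\]
This is at most $e^{\delta n}$ if $L$ is large in terms of $A$ and $\delta$.
\end{proof}

For an integer $A\ge1$, let $\mathcal F_A$ consist of the integer series $f=1+\sum c_kz^k$ with $|c_k|\le A$ and
\[
\liminf_{\eps\searrow0}\big(J(\eps)-\tfrac12\log(1/\eps)\big)=-\infty .
\]
As $J$ is monotone, the same lower limit is obtained along $\eps=1/n$. So $\mathcal F_A$ is thin by Proposition \ref{count}. Let $E$ be the set of $\beta$ with $\Delta_\beta\in\bigcup_A\mathcal F_A$. Since $\Delta_\beta(1/\beta)=0$, Lemma \ref{cover} shows that $E$ has dimension zero.

Let $\beta\notin E$ and $f=\Delta_\beta$. The function $g=\log(\sqrt\eps\,|f_\eps|)$ satisfies $\av g\ge-C$ for $\eps\le1$, and $\av{g_+}\le\av{e^{2g}}\le C$ by Parseval's identity. So $\av{|g|}$ is bounded. By Lemma \ref{green}(i), for every $\psi\in C^2(\T)$,
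\begin{equation}\label{JO1}
J_\psi(\eps)=\frac{\av\psi}2\log\frac1\eps+O(1),\qquad0<\eps\le1 .
\end{equation}

For (i), note that $J$ is unbounded, so there are infinitely many zeros. Taking $\eps=1/k$ in \eqref{legendre} gives the upper bound. The lower bound is the case $\alpha=1/2$ of the implication
\begin{equation}\label{lower}
J(\eps)\ge\alpha\log\frac1\eps-C\ \text{ for all }\eps>0\quad\Longrightarrow\quad t_1+\dots+t_k\ge\alpha\log k-C .
\end{equation}
It holds for $0<\alpha\le1$ by \eqref{legendre}, because $\alpha\log(kt_k)\le kt_k$.

For (ii), we have $\frac\eps2N(\eps)\le J(\eps/2)-J(\eps)=O(1)$. In the other direction, choose a nonzero $\psi\in C^2(\T)$ supported in $I$, with $0\le\psi\le1$. For $L>1$ and $L\eps\le1$, \eqref{JO1} gives
\[
L\eps\,N(\eps,I)\ge J_\psi(\eps)-J_\psi(L\eps)\ge\tfrac12\av\psi\log L-C,
\]
with $C$ independent of $L$ and $\eps$. The right side is positive for a large fixed $L$. \qed

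\begin{remark}\label{residual}
The bases $\beta_0$ for which $\Delta_{\beta_0}$ is a polynomial are dense \cite{Pa}, and $\Delta_\beta\to\Delta_{\beta_0}$ locally uniformly as $\beta\searrow\beta_0$ \cite[Lemma 3.3]{FLP}. So for each $D$, the set of $\beta$ with $J(\eps)<\frac12\log(1/\eps)-D$ for some $\eps$ contains a dense open set. By Baire's theorem and \eqref{legendre}, the conclusion of Theorem \ref{dimzero}(i) fails on a residual set.
\end{remark}

\subsection{Proof of Theorem \ref{general}}\label{pfgen}

The coefficients of $\Delta$ may now grow polynomially. The step function must then capture almost all the mass of a Poisson integral, and we achieve this by choosing the scale. The following lemma is proved in Appendix \ref{appD}.

\begin{lemma}\label{minorant}
For $0<\delta<1$ there are $H>1$ and, for all large $n$, families $\mathcal U_n$ of at most $e^{\delta n}$ step functions on $\T$ with the following property. For every large integer $m$ and every $v\ge0$ with $\av v\le1$, there are an integer $n\in[m/H,m]$ and $U\in\mathcal U_n$ such that
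\[
U\le P_{1/n}*v,\qquad\av U\ge\av v-\delta .
\]
\end{lemma}

Fix $d$ and $0<\eta<1/2$. Let $\mathcal F_{d,\eta}$ be the set of $f\in\G_d$ such that
\begin{equation}\label{deficit}
J(1/m)\le(\tfrac12-\eta)\log m
\end{equation}
for infinitely many integers $m$. We show that this family is thin.

Let $0<\delta\le\eta/(2d+4)$, and suppose that \eqref{deficit} holds for a large $m$. Put $\Lambda=(d+2)\log m$. Then $|f_{1/m}|\le e^\Lambda$, so $v=1-\Lambda^{-1}\log|f_{1/m}|$ is nonnegative. Its mean is $1-J(1/m)/\Lambda\le1$.

Take $n$ and $U$ from Lemma \ref{minorant}, and let $\eps=1/m+1/n\le2/n$. By \eqref{poisson}, $\log|f_\eps|\le\Lambda(1-U)$. Consequently
\[
e^{2\Lambda U-2\Lambda\av U}|f_\eps|^2\le e^{2\Lambda(1-\av U)}\le e^{2J(1/m)+2\delta\Lambda}\le m^{1-\eta}.
\]
Apply Lemma \ref{predict} with the function $\Lambda U$, $B=(n+1)^d$ and $Y=m^{1-\eta}$. For given $n$, $m$ and $U$, it leaves $\exp(O(n^{1-\eta}\log n))$ possible vectors $(c_1,\dots,c_n)$. For given $n$ there are at most $Hn$ choices of $m$ and $e^{\delta n}$ choices of $U$. The total is at most $e^{2\delta n}$ for large $n$. Since $n\ge m/H$ tends to infinity with $m$, the family is thin.

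Let $E'$ be the set of $\beta>1$ such that $1/\beta$ is a zero of a member of some $\mathcal F_{d,\eta}$, with $d$ an integer and $\eta$ rational. It has dimension zero by Lemma \ref{cover}. If $T$ has constant slope $\beta\notin E'$, then the series $\Delta$ of Lemma \ref{det} belongs to none of these families. By monotonicity, $J(\eps)\ge\alpha\log(1/\eps)-C_\alpha$ for all $\eps>0$ and $0<\alpha<1/2$. So there are infinitely many zeros, and \eqref{lower} completes the proof. \qed

\subsection{Proof of Corollary \ref{length}}\label{pflength}

The Riesz projections of the eigenvalues with $t_j>\eps$ give an expansion of length at most $N(\eps)$. By the spectral radius formula it satisfies \eqref{expansion}, even in $BV$. Thus $\mathfrak m_F(\eps)\le N(\eps)$.

For the converse we use \eqref{resolvent} and \eqref{phiQ} from Appendix \ref{appA}, with $\mu_F=F(1)\delta_1-F'(y)\,dy$. They show that, up to a function holomorphic in $|z|<1$, the generating function $\sum_r(\beta z)^r\W^rF$ equals
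\[
\frac{G_F(z)}{\Delta_\beta(z)}\sum_{k\ge0}z^k\chi_{[0,b_k]},\qquad G_F(z)=F(1)-\sum_{k\ge0}z^{k+1}\int_0^1F'd_k\,dy .
\]
For each $|z|<1$ the sum of characteristic functions is nonzero in $L^1$, since it tends to $1$ as $x\nearrow1$.

Because $F'\in BV$, Lemma \ref{mix} gives some $\rho<1$ with
\[
\int_0^1F'd_k\,dy=\int_0^1(\W^kF')\,d_0\,dy=\bar d\,\big(F(1)-F(0)\big)+O(\rho^k).
\]
So $G_F$ is meromorphic in $|z|<1/\rho$. Moreover,
\[
G_F(1/\beta)=F(1)-\int_0^1yF'(y)\,dy=\int_0^1F\,dy\ne0 .
\]
Hence $G_F$ has a finite number $C_F$ of zeros in the unit disk, counted with multiplicity. The poles of the generating function in $|z|<e^{-\eps}$ therefore have total order at least $N(\eps)-C_F$. On the other hand, \eqref{expansion} forces this total order to be at most $m_1+\dots+m_s$.

This proves $\mathfrak m_F(\eps)=N(\eps)+O(1)$. The remaining assertions follow from Theorems \ref{weyl} and \ref{dimzero}. \qed

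\appendix

\section{The determinant and its zeros}\label{appA}

\subsection{Proof of Lemma \ref{det}}

Write $\chi_y=\chi_{[0,y]}$, so that $\chi_0=0$ in $BV$. Every $f\in BV$ has a unique representation $f=\int\chi_y\,d\mu_f(y)$, where $\mu_f$ is a complex measure on $(0,1]$ and the integral is taken in $L^1$. The total variation $\|f\|:=\|\mu_f\|$ is an equivalent norm on $BV$.

The function $\beta\W\chi_y$ is the sum of the characteristic functions of the intervals $T\big((x_{i-1},x_i)\cap[0,y]\big)$. Each of these is a difference of two functions $\chi_e$. At most one endpoint is not a one-sided value of $T$ at some $x_i$. Hence
\[
\beta\W\chi_y=s(y)\chi_{\tau(y)}+\sum_{l=1}^q\varphi_l(y)\chi_{e_l},
\]
with fixed points $e_l\in(0,1]$, a piecewise affine $\tau$, a step function $s$ with values $\pm1$, and integer-valued step functions $\varphi_l$.

Put $\Q f=\int s(y)\chi_{\tau(y)}\,d\mu_f(y)$ and $\varphi_l[f]=\int\varphi_l\,d\mu_f$. Then $\|\Q\|\le1$ and $\beta\W f=\Q f+\sum_l\varphi_l[f]\chi_{e_l}$. For $|z|<1$ let $R(z)=(1-z\Q)^{-1}$ and
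\[
\Delta(z)=\det\big(\delta_{ll'}-z\,\varphi_l[R(z)\chi_{e_{l'}}]\big)_{l,l'=1}^q .
\]
The assertions about the spectrum and the multiplicities are the Weinstein--Aronszajn formula for this finite rank perturbation of $\Q$ \cite[Section IV.6]{Ka}.

Each $\Q^k\chi_e$ has the form $\pm\chi_y$, so the matrix entries have bounded integer Taylor coefficients. As $\Delta(0)=1$, we get $\Delta\in\G_d$ for some $d$. The operator $1-\W$ is not surjective, because $\W$ preserves integrals. Hence $\Delta(1/\beta)=0$.

For $T_\beta$ we have $\beta\W\chi_y=\chi_{T_\beta(y)}+d_0(y)\chi_1$. So we can take $q=1$, $e_1=1$ and $\varphi=d_0$. Then $\Q^k\chi_1=\chi_{b_k}$ and
\begin{equation}\label{phiQ}
\varphi[\Q^kf]=\int d_k\,d\mu_f ,
\end{equation}
which gives $\Delta=\Delta_\beta$. Inverting the rank one perturbation, we also obtain
\begin{equation}\label{resolvent}
(1-z\beta\W)^{-1}f=R(z)f+\frac{z\,\varphi[R(z)f]}{\Delta_\beta(z)}\sum_{k\ge0}z^k\chi_{b_k}.
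\end{equation}
\qed

\subsection{Proof of Lemma \ref{green}}

Let $u(t,\theta)=\log|f_t(\theta)|$. For $0<t\le1$ we have $u\le C\log(e/t)$ and $\av{u(t,\cdot)}\ge0$. Therefore
\begin{equation}\label{L1}
\av{|u(t,\cdot)|}\le C\log(e/t).
\end{equation}

(i) In the sense of distributions, $(\partial_t^2+\partial_\theta^2)u=2\pi\sum_j\delta_{(t_j,\theta_j)}$. Averaging against $\psi$ gives
\[
\frac{d^2}{dt^2}\big(J_\psi(t)-\av{\psi\,u(t,\cdot)}\big)=\av{\psi''u(t,\cdot)}.
\]
The right side is integrable on $(0,1)$ by \eqref{L1}. So the continuous function in parentheses is Lipschitz on $(0,1]$, which proves (i).

(ii) Apply the Poisson--Jensen formula in the disk of radius $e^{-\eps/2}$. On $|z|=e^{-\eps}$ the Poisson integral is $O(\eps^{-1}\log(1/\eps))$ by \eqref{L1}. The number of Green function terms is
\[
N(\eps/2)\le4J(\eps/4)/\eps=O(\eps^{-1}\log(1/\eps)).
\]
The term of a zero $z_j$ lies between $0$ and $\log(2/|z-z_j|)$, so its $L^m$ norm on the circle is bounded in terms of $m$ alone. Adding these bounds proves (ii). \qed

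\section{The digits of a random point}\label{appB}

In this appendix and the next, $T=T_\beta$ with $\beta$ in a fixed interval $K=[\beta_-,\beta_+]\subset(1,\infty)$, and $A=\lfloor\beta_+\rfloor$. Constants are uniform in $\beta\in K$. Unless stated otherwise, $x$ is uniformly distributed on $[0,1)$.

A word $v=(v_0,\dots,v_{m-1})$ of nonnegative integers is \emph{$\beta$-admissible} if the set $[v]$ of $x\in[0,1)$ whose digits begin with $v$ is nonempty. We use three standard facts \cite{Re,Pa}:
\begin{itemize}
\item $v$ is admissible exactly when $\sum_{k=j}^{m-1}v_k\beta^{j-k-1}<1$ for all $j$. In particular it remains admissible when $\beta$ increases.
\item $[v]$ is an interval, which $T^m$ maps affinely with slope $\beta^m$ onto some $[0,\ell_v)$.
\item There are at most $\beta^{m+1}/(\beta-1)$ admissible words of length $m$.
\end{itemize}

\begin{lemma}\label{mix}
There are $C$ and $\rho<1$ such that for all $\beta\in K$ and $m,r\ge0$:
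\begin{enumerate}
\item $\|\W^rf-h\int_0^1f\,dx\|\le C\rho^r\|f\|$ for all $f\in BV$;
\item the joint law of $(d_0,\dots,d_{m-1})$ and $T^{m+r}x$ is within $C\rho^r$, in total variation, of the product of its first marginal with $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the compact set of all pairs $(\beta,(a_k))\in K\times\{0,\dots,A\}^{\mathbb N_0}$ with $a_0\ge1$ and $\sum a_k\beta^{-k-1}=1$. The function
\[
\frac{1-\sum_ka_k(u/\beta)^{k+1}}{1-u}
\]
is holomorphic in $|u|<\beta_-$ and depends continuously on the pair. It is positive at $u=1$. It has no other zero in $|u|\le1$, because $a_0\ge1$ makes the real part of the numerator positive there. By compactness its modulus is bounded below on a fixed disk $|u|\le1/\rho$, with $1<1/\rho<\beta_-$.

By \eqref{resolvent}, the only singularity of $(1-u\W)^{-1}$ in this disk is a simple pole at $1$, whose residue has range $\C h$. The operator is uniformly bounded on the boundary circle. Cauchy's formula gives $\W^r=\Pi+O(\rho^r)$ for an operator $\Pi$ with range $\C h$. Conservation of integrals forces $\Pi f=h\int f$, and (i) follows.

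For an admissible $v$ of length $m$ we have $\W^m\chi_{[v]}=\beta^{-m}\chi_{\ell_v}$, which has norm $\beta^{-m}$. Apply (i) to these functions and sum over the $O(\beta^m)$ words to obtain (ii).
\end{proof}

For $k\le l$, part (ii) shows that
\begin{equation}\label{cov}
\E(d_k-\bar d)(d_l-\bar d)=O(\rho^{l-k}),\qquad\E(d_k-\bar d)(d_l-\bar d)=\Gamma(l-k)+O(\rho^k).
\end{equation}
It follows that $\Gamma(k)=O(\rho^{|k|})$ and that
\begin{equation}\label{bessel}
\E\Big|\sum_k\alpha_k(d_k-\bar d)\Big|^2\le C\sum_k|\alpha_k|^2 .
\end{equation}
The error in the second formula of \eqref{cov} is then $O(\min(\rho^k,\rho^{l-k}))$, which is summable over $k\le l$. Hence
\begin{equation}\label{var}
\E\Big|\sum_{k<m}(d_k-\bar d)e^{-ik\theta}\Big|^2=mS_\beta(\theta)+O(1).
\end{equation}

\subsection{Proof of Lemma \ref{spec}}

Continuity in $\theta$ follows from the decay of $\Gamma$.

Next let $\beta,\beta'\in K$ and $\delta=|\beta-\beta'|$. If the first $k$ digits of $x$ agree in the two bases, then $|T_\beta^kx-T_{\beta'}^kx|\le k\beta_+^k\delta$ by induction. The next digits can differ only if $\beta T_\beta^kx$ is within $(k+1)\beta_+^{k+1}\delta$ of an integer. The density of $T_\beta^kx$ is bounded by Lemma \ref{mix}. So the first $2r+1$ digits agree outside a set of measure $C_1^r\delta$, for a constant $C_1$ and all $r\ge1$.

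For $0\le k\le r$, the covariance of $d_r$ and $d_{r+k}$ is $\Gamma(k)+O(\rho^r)$. Thus
\[
\|S_\beta-S_{\beta'}\|_\infty\le Cr(\rho^r+C_1^r\delta).
\]
Choosing $r$ as a small multiple of $\log(1/\delta)$ gives H\"older continuity.

It remains to prove positivity. Call $v$ \emph{full} if $\ell_v=1$. In that case $vv'$ is admissible exactly when $v'$ is, and $\ell_{vv'}=\ell_{v'}$. The probability that the first $m$ digits form a full word is $(\W^m\chi_1)(1^-)$, which tends to $h(1^-)>0$.

Choose $L$ with $\beta^{-1}+\beta^{-L}\le1$. Then the two words $00\cdots0$ and $10\cdots0$ of length $L$ are full. In an admissible word of length $sL$, call $j<s$ \emph{free} if the first $jL$ letters form a full word and the next $L$ letters form one of these two words. Exchanging the two words at a free index preserves admissibility, the length of the cylinder and the set of free indices.

So, given the free indices and all the other letters, the digits $d_{jL}$ at free $j$ are independent fair bits. The left side of \eqref{var}, with $m=sL$, is therefore at least one quarter of the expected number of free indices. That expectation is $(2\beta^{-L}h(1^-)+o(1))s$. We conclude that $S_\beta\ge\beta^{-L}h(1^-)/(2L)>0$. \qed

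\section{From random points to typical bases}\label{appC}

Let $\eps$ be small, $n=\lceil\log^2(1/\eps)\rceil$ and $M=\lceil\eps^{-2}\rceil$. For a word $u$ of length $n$, let $K_u$ be the set of $\beta\in K$ with $(a_0,\dots,a_{n-1})=u$. We consider only nonempty $K_u$, and put $\beta_u=\sup K_u$.

\begin{lemma}\label{transfer}
We have $\beta_u-\beta=O(\eps^\infty)$ for $\beta\in K_u$, uniformly in $u$. Suppose that for each $u$ we are given a set $\mathcal A_u$ of $\beta_u$-admissible words of length $M$, whose cylinders in base $\beta_u$ have total length at most $\eta$. Then
\[
\sum_u\big|\{\beta\in K_u:\ (a_n,\dots,a_{n+M-1})\in\mathcal A_u\}\big|\le Cn(\eta+\beta_-^{-n}).
\]
\end{lemma}

\begin{proof}
Suppose that $\beta<\beta'$ in $K$ share $a_0,\dots,a_{m-1}$. The function $g(s)=1-\sum_{k<m}a_ks^{-k-1}$ satisfies $g(\beta)\ge0$, $g(\beta')\le(\beta')^{-m}$ and $g'(s)\ge s^{-2}$. Hence
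\begin{equation}\label{diam}
\beta'-\beta\le\beta_+^2(\beta')^{-m}.
\end{equation}
With $m=n$ this proves the first assertion.

Now take $m=M+2n$. The first assertion gives $(\beta_u/\beta)^m\le C$ on $K_u$. By \eqref{diam}, the $\beta\in K_u$ with a prescribed word $(a_n,\dots,a_{m-1})$ form a set of diameter at most $C\beta_u^{-m}$. This word consists of the first $M+n$ digits of $T_\beta^n(1)\in[0,1)$, so it is $\beta_u$-admissible.

We count in base $\beta_u$. If $\ell_v\le\beta_u^{-j}$, then every admissible continuation of $v$ begins with $j$ zeros. Taking the largest such $j\le n$, we see that $v$ has at most $C(\beta_u^n\ell_v+1)$ continuations of length $n$. For $v$ of length $M$ we have $\ell_v=\beta_u^M|[v]|$. So the words of $\mathcal A_u$ have at most $C(\beta_u^{M+n}\eta+\beta_u^M)$ continuations altogether. The term of the sum indexed by $u$ is thus at most $C\beta_u^{-n}(\eta+\beta_-^{-n})$.

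Finally, cover $K$ by $O(n)$ intervals $[s-1/n,s]$ with $s\in K$. If $\beta_u$ lies in such an interval, then $(u_1,\dots,u_{n-1})$ is $s$-admissible and $\beta_u^{-n}\le Cs^{-n}$. There are $O(s^n)$ such $u$. Hence $\sum_u\beta_u^{-n}\le Cn$.
\end{proof}

For each $u$ we introduce the random polynomial
\[
F_x(z)=1-\sum_{k<n}u_kz^{k+1}-\sum_{k<M}d_k(x)z^{n+k+1},
\]
with digits in base $\beta_u$. If $\beta\in K_u$, then $(a_n,\dots,a_{n+M-1})$ is $\beta_u$-admissible. For $x$ in its cylinder and fixed $w\in\HH$,
\begin{equation}\label{tail}
\sup_\theta\big|(\Delta_\beta-F_x)(e^{-\eps w-i\theta})\big|=O(e^{-c/\eps}),\qquad c=c(w)>0.
\end{equation}

\subsection{Proof of Lemma \ref{clt}}

Fix $u$ and a test function $\Phi$, and write $S=S_{\beta_u}$. Constants may now also depend on $\mathbf w$. Put
\[
Y_\theta(w)=\sqrt\eps\,F_x(e^{-\eps w-i\theta}),\qquad\Phi^0(\theta,y)=\Phi(\theta,y)-\E\,\Phi\big(\theta,S(\theta)^{1/2}Z(\mathbf w)\big).
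\]
We will prove that
\begin{equation}\label{second}
\E\,\av{\Phi^0(\theta,Y_\theta(\mathbf w))}^2\le C\eps^{1/11}.
\end{equation}
The left side is the average over $(\theta,\theta')\in\T^2$ of
\begin{equation}\label{pair}
\E\big[\Phi^0(\theta,Y_\theta(\mathbf w))\,\Phi^0(\theta',Y_{\theta'}(\mathbf w))\big].
\end{equation}
Discarding a set of pairs of measure $O(\eps^{1/10})$, we may assume that $2\theta$, $2\theta'$ and $\theta\pm\theta'$ are at distance at least $\eps^{1/10}$ from $2\pi\Z$.

\emph{Step 1: blocks.} Let $p=\lfloor\eps^{-1/5}\rfloor$, $q=p+n$ and $m_j=jq+2n+1$. With $0\le j<\lfloor M/q\rfloor$, define
\[
\xi_j(\theta)=\sum_{l<p}(d_{jq+n+l}-\bar d)e^{-il\theta},\qquad\widetilde Y_\theta(w)=-\sqrt\eps\sum_je^{-m_j(\eps w+i\theta)}\xi_j(\theta).
\]
Let $z=e^{-\eps w-i\theta}$. Then $Y_\theta(w)-\widetilde Y_\theta(w)$ is the sum of a deterministic term and of a term $\sum\alpha_k(d_k-\bar d)$. The deterministic term is
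\[
O\big(\sqrt\eps\,(n+|1-z|^{-1})\big)=O(\eps^{2/5}).
\]
The indices outside the blocks contribute $O(n/q)$ to $\sum|\alpha_k|^2$. Those inside contribute $O(\eps^2p^2)$, since $e^{-\eps wl}-1=O(\eps p)$. By \eqref{bessel}, replacing $Y$ by $\widetilde Y$ changes \eqref{pair} by $O(\sqrt n\,\eps^{1/10})$.

\emph{Step 2: independence.} Each block is preceded by a gap of $n$ digits. By repeated use of Lemma \ref{mix}(ii), we may replace the blocks by independent copies of $(d_0,\dots,d_{p-1})$ under $\nu$. The cost is $O(M\rho^n)=O(\eps^\infty)$.

The vector $(\widetilde Y_\theta(\mathbf w),\widetilde Y_{\theta'}(\mathbf w))$ is now a sum of independent centered vectors. The $j$-th has norm at most $C\sqrt\eps\,p\,e^{-c\eps qj}$. The sum of their third absolute moments is therefore $O(\sqrt\eps\,p^2)=O(\eps^{1/10})$.

\emph{Step 3: covariances.} For any angles $\vartheta,\vartheta'$,
\[
\E\,\xi_j(\vartheta)\overline{\xi_j(\vartheta')}=\sum_{l,l'<p}\Gamma(l-l')e^{-il\vartheta+il'\vartheta'}.
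\]
Sum first with $l-l'$ fixed. The result is $pS(\vartheta)+O(1)$ if $\vartheta=\vartheta'$, and $O(1/\operatorname{dist}(\vartheta-\vartheta',2\pi\Z))$ otherwise. Also $\overline{\xi_j(\vartheta)}=\xi_j(-\vartheta)$, and
\[
\eps\sum_je^{-m_j\eps(w+\overline{w'})}=\frac{1+O(\eps q)}{q\,(w+\overline{w'})}.
\]
It follows that $\E\,\widetilde Y_\theta(w)\overline{\widetilde Y_\theta(w')}=S(\theta)/(w+\overline{w'})+O(\eps^{1/10})$, and likewise for $\theta'$. All the other second moments involve one of the frequencies $2\theta$, $2\theta'$, $\theta\pm\theta'$, and they are $O(\eps^{-1/10}/q)=O(\eps^{1/10})$. So the real covariance matrix is within $O(\eps^{1/10})$ of that of
\[
\big(S(\theta)^{1/2}Z(\mathbf w),\ S(\theta')^{1/2}Z'(\mathbf w)\big),
\]
where $Z'$ is an independent copy of $Z$.

\emph{Step 4: conclusion.} Lindeberg's replacement argument gives the following standard estimate, for independent centered vectors $V_j$ and a centered Gaussian vector $V$ of fixed dimension:
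\[
\Big|\E\Psi\Big(\sum V_j\Big)-\E\Psi(V)\Big|\le C\|\Psi\|_{C^3}\Big(\sum\E|V_j|^3+\Big\|\operatorname{Cov}\sum V_j-\operatorname{Cov}V\Big\|\Big).
\]
We apply it with $\Psi(y,y')=\Phi^0(\theta,y)\Phi^0(\theta',y')$ and the Gaussian vector of Step 3. Then $\E\Psi(V)=0$ by independence. Thus \eqref{pair} is $O(\sqrt n\,\eps^{1/10})$, which proves \eqref{second}.

Let $\mathcal A_u$ consist of the words $(d_0,\dots,d_{M-1})$ for which $|\av{\Phi^0(\theta,Y_\theta(\mathbf w))}|>\frac12\eps^{1/40}$. By Chebyshev's inequality, Lemma \ref{transfer} applies with $\eta=C\eps^{1/11-1/20}$. It excludes a set of bases of measure $O(\eps^{1/40})$.

For the remaining $\beta\in K_u$ we replace $F_x$ by $\Delta_\beta$ and $S_{\beta_u}$ by $S_\beta$. This costs $O(\eps^\infty)$, by \eqref{tail} and Lemmas \ref{spec} and \ref{transfer}. So the inequality of Lemma \ref{clt} holds for these bases, with $\eps=\eps_k$ and $\Phi=\Phi_k$. Since $\sum_k\eps_k^{1/40}<\infty$ and $K$ is arbitrary, the Borel--Cantelli lemma finishes the proof. \qed

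\subsection{Proof of Lemma \ref{small}}

The nonzero polynomials of degree less than $n$ with integer coefficients in $[-A,A]$ have at most $n(2A+1)^n$ roots altogether. For small $\eps$, the $\theta$ for which $z=e^{-\eps-i\theta}$ is within $e^{-n^2}$ of such a root form a set of measure at most $\beta_-^{-n}$. For any other $\theta$, each of these polynomials has modulus at least $e^{-n^3}$ at $z$.

Fix such a $\theta$, and work in base $\beta_u$. If $x\ne x'$ and $T^nx=T^nx'$, then $F_x-F_{x'}$ is $z^{n+1}$ times one of these polynomials. Hence
\[
|F_x(z)-F_{x'}(z)|\ge\tfrac12e^{-n^3}>4e^{-n^4}.
\]
So $T^n$ is injective on $\{x:|F_x(z)|\le2e^{-n^4}\}$. Since $T^n$ has slope $\beta_u^n$, this set has measure at most $\beta_-^{-n}$.

By Fubini's theorem and Markov's inequality,
\[
\big|\{\theta:\ |F_x(e^{-\eps-i\theta})|\le2e^{-n^4}\}\big|\le\beta_-^{-n/2}
\]
outside a set of $x$ of measure $C\beta_-^{-n/2}$. Now apply Lemma \ref{transfer} and \eqref{tail}, noting that $e^{-c/\eps}=o(e^{-n^4})$. The set in Lemma \ref{small} has measure at most $\beta_-^{-n/2}=O(\eps^\infty)$, except for a set of $\beta\in K$ of measure $O(\eps^\infty)$. We conclude by the Borel--Cantelli lemma. \qed

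\section{Proofs of the lemmas on thin families}\label{appD}

\subsection{Proof of Lemma \ref{cover}}

Fix $0<r<r_1<1$. Constants depend only on $d$, $r$ and $r_1$. Let $f\in\G_d$ vanish at $z_0$, with $|z_0|\le r$, and let $p$ be its Taylor polynomial of degree $n$. Then $|p(z_0)|\le Cn^dr^n$.

We have $p(0)=1$, and $p$ is uniformly bounded on compact subsets of the unit disk. By Jensen's formula it has at most $k_0=O(1)$ zeros $z_i$ in $|z|<r_1$. Dividing $p$ by the Blaschke product of these zeros for that disk leaves a zero-free function $g$, with $|g|\le C$ and $|g(0)|\ge1$. Harnack's inequality for $\log(C/|g|)$ gives $|g(z_0)|\ge c>0$. Thus
\[
\prod_i\frac{|z_0-z_i|}2\le Cn^dr^n .
\]
For large $n$, it follows that $z_0$ is within $e^{-c_1n}$ of some $z_i$, for a constant $c_1>0$.

So the zeros in $|z|\le r$ of a thin family lie in the upper limit of a sequence of sets, the $n$-th being a union of at most $k_0e^{\delta n}$ disks of radius $e^{-c_1n}$. Their Hausdorff dimension is at most $\delta/c_1$. Let $\delta\searrow0$, and then $r\nearrow1$. \qed

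\subsection{Proof of Lemma \ref{minorant}}

Divide $\T$ into $q=\lceil6\pi n/\delta\rceil$ equal \emph{cells}, and let $L$ be a large integer. Let $\mathcal U_n$ consist of the functions with values in $\frac\delta3\mathbb N_0$ and mean at most $1$ which are constant on each of at most $4q/L$ arcs, these arcs being unions of cells and partitioning $\T$. In units of $\delta/3$, the values on the arcs add up to at most $3q/\delta$. Hence, for large $n$,
\[
\#\mathcal U_n\le\sum_{j\le4q/L}\binom qj\binom{\lfloor3q/\delta\rfloor+j}j\le\exp\Big(C_\delta\,n\,\frac{\log L}L\Big).
\]
We fix $L$ so that this is at most $e^{\delta n}$.

Given $v$, put $V_n=P_{1/n}*v$. Let $\sum o_kz^k$ be the outer function in the unit disk with boundary modulus $e^{-v}$. Its modulus on the circle of radius $e^{-1/n}$ is $e^{-V_n}$, and $\sum|o_k|^2\le1$. Summing over powers of two, we get
\[
\sum_{n=2^j}n^{-2}\av{|(e^{-V_n})'|^2}\le\sum_k|o_k|^2\sum_{n=2^j}(k/n)^2e^{-2k/n}\le C
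\]
with an absolute constant $C$. Let $\gamma>0$. If $H$ is large in terms of $\gamma$ and $m\ge H$, then some power of two $n\in[m/H,m]$ satisfies
\begin{equation}\label{flat}
\int_\T|(e^{-V_n})'|\,d\theta\le\gamma n .
\end{equation}
Fix this $n$ and write $V=V_n$.

Collect the cells into consecutive groups of $L$, the last group possibly shorter. Call a group \emph{flat} if $V$ oscillates by at most $\delta/3$ on it. Partition $\T$ into the flat groups and the individual cells of the other groups. On each piece, let $U$ be the infimum of $V$ rounded down to a multiple of $\delta/3$.

Clearly $U\le V$. By \eqref{poisson} we have $|V'|\le nV$, so on a cell $\inf V\ge e^{-\delta/3}\sup V$. On both kinds of pieces, therefore, $U\ge(1-\delta/3)V-2\delta/3$. Since $\av V=\av v\le1$, this gives $\av U\ge\av v-\delta$.

It remains to count the pieces. There are at most $q/L+1$ flat groups. The groups on which $\inf V\ge L$ contain at most $q/L$ cells, because $\av V\le1$. On any other group which is not flat, $e^{-V}$ varies by at least $e^{-L}(1-e^{-\delta/3})$. By \eqref{flat}, these last groups contain at most
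\[
\frac{Le^L\gamma n}{1-e^{-\delta/3}}
\]
cells. This is at most $q/L$ once $\gamma$ is chosen small in terms of $\delta$ and $L$. For large $m$ there are thus at most $4q/L$ pieces, and $U\in\mathcal U_n$. \qed

\end{document}
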